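# Adaptive conforming, discontinuous and hybrid Galerkin methods are instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard adaptive loop with Dörfler marking converges linearly and is instance optimal for every stable, local and consistent discretization of a diffusion problem, in a sense made precise below. This holds in every dimension $d\ge2$, for every polynomial degree and for every bulk parameter $\theta\in(0,1)$. It covers conforming, Crouzeix–Raviart, mixed, DG, HDG and weak Galerkin methods. Penalty parameters need only make the method stable.

## 1. Introduction

Hong, Wang, Wu and Xu [HWWX] place conforming, nonconforming, mixed, discontinuous Galerkin (DG), hybridizable DG (HDG) and weak Galerkin (WG) methods in one framework, and study their stability and accuracy on a given mesh. We give a unified theory for the case in which the method chooses its own meshes.

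An adaptive method is *rate optimal* if it attains every algebraic rate that the best meshes attain. It is *instance optimal* if each computed mesh is, up to a constant, as accurate as the best mesh with a fixed fraction of its new elements. The second property implies the first.

**Known results.**

- *Conforming elements.* Dörfler marking is rate optimal for small $\theta$ [S07, CKNS]; see [CFPP] for nonconforming and mixed analogues. Diening and Storn [DS] recently proved rate optimality for all $\theta<1$ for Lagrange elements. Li [L] proved rate optimality of maximum marking under an interior node property.
- *Instance optimality* without coarsening is known in two dimensions, for a specially modified maximum marking, with Lagrange [DKS, IP] and Crouzeix–Raviart [KS] elements.
- *DG.* The symmetric interior penalty method contracts [KP07] and is rate optimal for small $\theta$ [BN], provided the penalty is sufficiently large, possibly larger than stability requires. For all stable penalties, Kreuzer and Georgoulis [KG] proved convergence without a rate. Gudi and Guzmán [GG] proved contraction for lowest-order weakly penalized variants.
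- *HDG and WG.* Contraction of HDG is known under a smallness condition on the stabilization [CNZ]. Rate optimality is known for a modified WG method [XCCZ].

**New results.** Theorems 1 and 2 give linear convergence and instance optimality for all the families named in the abstract. To my knowledge, the following consequences are new.

1. Dörfler marking is instance optimal. This is new even for linear conforming elements in the plane.
2. An adaptive loop without coarsening is instance optimal in dimension $d\ge3$.
3. Adaptive DG methods, including nonsymmetric ones, converge linearly and optimally for every stable penalty. The same holds for the HDG and WG methods of Section 8 with any positive stabilization constant.

The usual proofs need quasi-orthogonality, whose general form [F] requires nested spaces and a fixed bilinear form. We use neither quasi-orthogonality nor discrete reliability. Instead we write all discrete problems in one sequence space. There the adaptive trajectory is uniformly totally bounded, which forces linear convergence. A counting argument then charges each marked element to a bisection of the optimal mesh.

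The sequence-space viewpoint comes from adaptive wavelet methods [CDD]. Reaching all $\theta<1$ through an $\ell^s$ bound with $s<2$ is an idea of [DS]. Intersecting two refinements, as in Section 7, is related to the lower diamond estimate of [DKS].

## 2. Setting and main results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polyhedron. Let $\mathcal T_0$ be a conforming simplicial mesh satisfying the matching condition of [S08]. Let $A$ be symmetric positive definite and constant on each element of $\mathcal T_0$. For $f\in L^2(\Omega)$, let $u\in H_0^1(\Omega)$ solve
$$a(u,v):=(A\nabla u,\nabla v)=(f,v)\qquad\text{for all }v\in H^1_0(\Omega).$$

### Meshes

Let $\mathbb T$ be the set of conforming newest vertex bisection refinements of $\mathcal T_0$, and let $\mathbb F$ be the set of all their simplices. Write $\mathcal T\le\mathcal T'$ if $\mathcal T'$ refines $\mathcal T$. A simplex $K$ of generation $g(K)$ has size $h_K=|K|^{1/d}\simeq2^{-g(K)/d}$.

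Let $\operatorname{refine}(\mathcal T,\mathcal M)$ be the coarsest conforming refinement in which all elements of $\mathcal M$ are bisected. We use three known facts.

- **(M1)** The meshes are uniformly shape regular, and the uniform refinements of $\mathcal T_0$ are conforming [S08].
- **(M2)** If $\mathcal T_{j+1}=\operatorname{refine}(\mathcal T_j,\mathcal M_j)$, then $\#\mathcal T_n-\#\mathcal T_0\lesssim\sum_{j<n}\#\mathcal M_j$ [BDD, S08].
- **(M3)** Each element of $\operatorname{refine}(\mathcal T,\mathcal M)$ lies a bounded number of generations below its ancestor in $\mathcal T$. This is proved in [GSS] for one marked element, and follows in general by taking overlays.

Let $N^n_{\mathcal T}(K)$ be the patch consisting of $K$ and $n$ layers of touching elements. Let $\mathcal P_p(\mathcal T)$ be the piecewise polynomials of degree at most $p$, with $\mathcal P_{-1}=\{0\}$. Put $S^p(\mathcal T)=\mathcal P_p(\mathcal T)\cap H_0^1(\Omega)$.

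We write $\Pi_k$ for the $L^2$ projection onto $\mathcal P_k$ on an element or face. Brackets $[\cdot]$ denote jumps, or traces on $\partial\Omega$. Local quantities are summed in squares, for example $e(\mathcal S)^2=\sum_{K\in\mathcal S}e(K)^2$.

### Errors and residuals

Fix $p\ge1$. For $K\in\mathbb F$ and $\mathcal T\in\mathbb T$ put
$$e(K)^2=\min_{q\in\mathcal P_p}\|\nabla(u-q)\|_K^2+h_K^2\min_{q\in\mathcal P_{p-2}}\|f-q\|_K^2+\zeta_K(u)^2,\qquad E(\mathcal T)=e(\mathcal T).$$
For most methods $\zeta\equiv0$. Then $E(\mathcal T)$ is equivalent to the usual total error, that is, the best error in $S^p(\mathcal T)$ plus data oscillation; see (3.3). For weakly stabilized hybrid methods we also allow
$$\zeta_K(v)=h_K^\nu\min_{q\in\mathcal P_k}\|\nabla(v-q)\|_K,\qquad \nu>0,\ k\ge1.\tag{2.1}$$

For $v\in\mathcal P_p(\mathcal T)$ define the residual indicator
$$\rho_{\mathcal T}(v;K)^2=h_K^2\|f+\operatorname{div}A\nabla v\|_K^2+h_K\|[A\nabla v\cdot n]\|^2_{\partial K\cap\Omega}+h_K^{-1}\|[v]\|_{\partial K}^2+\zeta_K(v)^2,$$
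and write $\rho_{\mathcal T}(v)=\rho_{\mathcal T}(v;\mathcal T)$.

### Admissible methods

A *method* assigns to each $\mathcal T$ a finite-dimensional Hilbert space $X_{\mathcal T}$, a discrete problem
$$b_{\mathcal T}(x_{\mathcal T},y)=f_{\mathcal T}(y)\qquad\text{for all }y\in X_{\mathcal T},$$
and indicators $\eta_{\mathcal T}(K)\ge0$. Write $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$.

The method is *admissible* if there are linear maps $\iota:S^p(\mathcal T)\to X_{\mathcal T}$, local generators $\varphi_{K,i}\in X_{\mathcal T}$ ($K\in\mathcal T$, $1\le i\le m$), and an integer $n_0\ge1$ with the properties below. The generators may be zero or redundant. We write $N(K)=N_{\mathcal T}^{n_0}(K)$. The integers $m,n_0$ and all constants are independent of $\mathcal T$ and $f$.

**(H1) Stability.** The forms $b_{\mathcal T}$ are uniformly bounded. They are either uniformly coercive, or symmetric and uniformly inf-sup stable.

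**(H2) Splitting.** Every $x\in X_{\mathcal T}$ can be written as $x=\iota w+\sum c_{K,i}\varphi_{K,i}$ with $w\in S^1(\mathcal T)$, and
$$\|x\|^2\simeq\min\big(\|\nabla w\|^2+|c|^2\big),$$
the minimum being over all such representations. This is an auxiliary space splitting in the sense of [X].

**(H3) Locality.** We have $b_{\mathcal T}(\varphi_{K',i'},\varphi_{K,i})=0$ unless $K'\in N(K)$. There are vector fields $\alpha_{K,i},\beta_{K,i}$, supported on $N(K)$ and of $L^2$ norm $\lesssim1$, such that
$$b_{\mathcal T}(\iota v,\varphi_{K,i})=(\nabla v,\alpha_{K,i}),\qquad b_{\mathcal T}(\varphi_{K,i},\iota w)=(\beta_{K,i},\nabla w)$$
for $v\in S^p(\mathcal T)$ and $w\in S^1(\mathcal T)$. These fields and the numbers $b_{\mathcal T}(\varphi_{K',i'},\varphi_{K,i})$ and $f_{\mathcal T}(\varphi_{K,i})$ depend on $\mathcal T$ only through $N(K)$.

**(H4) Consistency.** For $v\in S^p(\mathcal T)$ and $w\in S^1(\mathcal T)$,
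$$b_{\mathcal T}(\iota v,\iota w)=a(v,w),\qquad f_{\mathcal T}(\iota w)=(f,w),$$
$$|f_{\mathcal T}(\varphi_{K,i})-b_{\mathcal T}(\iota v,\varphi_{K,i})|\lesssim\rho_{\mathcal T}(v;N(K)).$$
If $p\le2$, the method may instead satisfy $f_{\mathcal T}(\iota w)=(f,\Pi_0w)$ on all meshes.

**(H5) Estimator.** We have $E(\mathcal T)\lesssim\eta_{\mathcal T}$. Whenever $x_{\mathcal T}=\iota v+\sum c_{K,i}\varphi_{K,i}$ with $v\in S^p(\mathcal T)$,
$$\eta_{\mathcal T}(K)^2\lesssim\rho_{\mathcal T}(v;N(K))^2+\sum_{K'\in N(K)}\sum_ic_{K',i}^2.$$

### The algorithm and the theorems

Fix $\theta\in(0,1)$ and $C_{\rm mark}\ge1$. For $j=0,1,\dots$:

1. Solve on $\mathcal T_j$ and compute the indicators $\eta_j(K)=\eta_{\mathcal T_j}(K)$.
2. Choose $\mathcal M_j\subset\mathcal T_j$ with $\eta_j(\mathcal M_j)^2\ge\theta\eta_j^2$, of cardinality at most $C_{\rm mark}$ times the minimum possible.
3. Set $\mathcal T_{j+1}=\operatorname{refine}(\mathcal T_j,\mathcal M_j)$.

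**Theorem 1.** *For every admissible method, $\eta_{\mathcal T}\simeq E(\mathcal T)$. For every $\theta\in(0,1)$ there are $C,c>0$ and $\varrho\in(0,1)$ such that, for all $j,n\ge0$,*
$$\eta_{j+n}\le C\varrho^n\eta_j\tag{2.2}$$
*and*
$$\eta_n\le C\min\big\{E(\mathcal T):\ \mathcal T\in\mathbb T,\ \#\mathcal T-\#\mathcal T_0\le c\,(\#\mathcal T_n-\#\mathcal T_0)\big\}.\tag{2.3}$$
*The constants depend only on $\mathcal T_0,A,p,\theta,C_{\rm mark}$, the choice of $\zeta$, and the constants in (H1)–(H5). In particular, they do not depend on $f$.*

**Theorem 2.** *With the estimators of Section 8, the following methods are admissible with $\zeta\equiv0$:*

- *Lagrange elements of any degree, and the Crouzeix–Raviart element;*
- *the symmetric, nonsymmetric and incomplete interior penalty methods, LDG, and the methods of Bassi et al. and Brezzi et al., of any degree $p\ge1$, for every penalty for which (H1) holds;*
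- *the Raviart–Thomas and Brezzi–Douglas–Marini mixed methods of any degree;*
- *the gradient-based HDG and WG methods of [HWWX], with stabilization $\gamma h^{-1}$ for any $\gamma>0$.*

*For cell degree $k\ge1$ and any positive stabilization constant, the following are admissible with $\zeta$ as in (2.1):*

- *the equal-order HDG method ($\nu=1$);*
- *the divergence-based HDG and WG methods and the mixed DG method of [HWWX] ($\nu=2$).*

*In every case $\eta_{\mathcal T}$ controls the broken energy error of the computed, or locally postprocessed, solution.*

Sections 3–7 prove Theorem 1, and Section 8 proves Theorem 2.

## 3. Local errors

If $K',K''$ are the children of $K$, then
$$e(K')^2+e(K'')^2\le e(K)^2.\tag{3.1}$$
Thus $E$ decreases under refinement.

Let $J:\mathcal P_p(\mathcal T)\to S^p(\mathcal T)$ average at interior Lagrange nodes and set boundary values to zero. The standard estimate [KP03] is
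$$h_K^{-2}\|v-Jv\|_K^2+\|\nabla(v-Jv)\|_K^2\lesssim\sum_{F\cap K\ne\emptyset}h_F^{-1}\|[v]\|_F^2.\tag{3.2}$$

On each $K$, let $q$ minimize $\|\nabla(u-q)\|_K$ over $\mathcal P_p$ and have the same mean as $u$. Put $I_{\mathcal T}u=Jq$. Its restriction to $K$ depends on $\mathcal T$ only through $N^1_{\mathcal T}(K)$. Since $[q]=[q-u]$, the trace and Poincaré inequalities and (3.2) give Veeser's localization estimate [Ve]:
$$\|\nabla(u-I_{\mathcal T}u)\|_K\lesssim e(N^1_{\mathcal T}(K)).\tag{3.3}$$

We also use the standard residual bounds [Vf, KP03]. The bubble function argument gives, for $v\in S^p(\mathcal T)$,
$$\rho_{\mathcal T}(v;K)\lesssim\|\nabla(u-v)\|_{N^1_{\mathcal T}(K)}+e(N^1_{\mathcal T}(K)).\tag{3.4}$$
Testing with $u-Jv$, subtracting its piecewise affine Scott–Zhang interpolant, and integrating by parts gives, for $v\in\mathcal P_p(\mathcal T)$,
$$E(\mathcal T)+\|\nabla_h(u-v)\|\lesssim\rho_{\mathcal T}(v)+\sup_{w\in S^1(\mathcal T)}\frac{(f,w)-(A\nabla_hv,\nabla w)}{\|\nabla w\|}.\tag{3.5}$$
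In both bounds the term $\zeta$ is handled by $|\zeta_K(u)-\zeta_K(v)|\lesssim\|\nabla(u-v)\|_K$.

Put $N^+(K)=N_{\mathcal T}^{n_0+2}(K)$. Then (3.3) and (3.4) imply
$$\rho_{\mathcal T}(I_{\mathcal T}u;N(K))\lesssim e(N^+(K)).\tag{3.6}$$

**Lemma 3.** *Let $\mathbb F(\mathcal T)$ consist of the elements of $\mathcal T$ and all their descendants. Then $e(\mathbb F(\mathcal T))\lesssim E(\mathcal T)$.*

*Proof.* Let $\mathcal T^0=\mathcal T$ and $\mathcal T^{i+1}=\operatorname{refine}(\mathcal T^i,\mathcal T^i)$. Let $u_i\in S^p(\mathcal T^i)$ be the conforming Galerkin solution, and put $\rho_i=\rho_{\mathcal T^i}(u_i)$.

Every nonzero term of $\rho_i$ carries a positive power of $h_K$, and every element is bisected. As in [CKNS], inverse estimates therefore give
$$\rho_{i+1}\le\varrho_0\rho_i+C\|\nabla(u_{i+1}-u_i)\|,\qquad\varrho_0<1.$$
The increments are $a$-orthogonal. By (3.5), (3.4), Céa's lemma and (3.3),
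$$\sum_iE(\mathcal T^i)^2\lesssim\sum_i\rho_i^2\lesssim\rho_0^2+\|\nabla(u-u_0)\|^2\lesssim E(\mathcal T)^2.$$
By (M3), the partition formed by the $n$-th generation descendants of the elements of $\mathcal T$ refines $\mathcal T^{\lfloor n/C\rfloor}$. Apply (3.1) and sum over $n$. ∎

## 4. One coordinate system for all meshes

For $K\in\mathbb F$, let $\mathcal N(K)$ be the union of the patches $N^+(K)$ over all meshes containing $K$. Its members have size comparable to $h_K$ and lie within distance $Ch_K$ of $K$. Hence $\#\mathcal N(K)\lesssim1$. The relation $K'\in\mathcal N(K)$ is symmetric.

### Hat functions

Let $\mathcal H$ be the set of pairs $\mu$ consisting of an interior vertex and its star of elements in some mesh of $\mathbb T$. Let $\psi_\mu$ be the corresponding hat function, normalized by $\|\nabla\psi_\mu\|=1$. Let $\Sigma_\mu$ be the union of the boundaries of the simplices of the star.

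Choose one simplex $K_\mu$ of the star and put $h_\mu=h_{K_\mu}$. Each simplex is chosen for boundedly many $\mu$. Let $\mathcal H(\mathcal T)$ consist of the pairs that occur in meshes $\mathcal T'\le\mathcal T$. This set grows under refinement.

For a sufficiently large constant $C_0$, define a matrix indexed by $\mathbb F\times\mathcal H$:
$$Z(K,\mu)=\begin{cases}(h_K/h_\mu)^{d/2}&\text{if }h_K\le C_0h_\mu\text{ and }\operatorname{dist}(K,\Sigma_\mu)\le C_0h_K,\\0&\text{otherwise.}\end{cases}$$
Define $W$ in the same way, with $\operatorname{supp}\psi_\mu$ in place of $\Sigma_\mu$. Fix the exponent
$$s=2-1/d.$$

**Lemma 4.** *The matrices $Z$ and $Z^\top$ are bounded on $\ell^2$ and on $\ell^s$. The matrix $W^\top$ is bounded on $\ell^s$.*

*Proof.* Split each matrix according to $n=g(K)-g(K_\mu)\ge-C$. In the $n$-th part the entries are $\lesssim2^{-n/2}$. Each $K$ interacts with $O(1)$ indices $\mu$. Each $\mu$ interacts with $O(2^{n(1-1/d)})$ simplices in $Z$, and with $O(2^n)$ simplices in $W$.

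By Schur's test, a matrix with entries at most $\epsilon$, at most $P$ nonzero entries per column and at most $Q$ per row has $\ell^t$ norm at most $\epsilon P^{1/t}Q^{1-1/t}$. The $n$-th parts of $Z$, $Z^\top$ and $W^\top$ therefore have norms $\lesssim2^{n\chi}$, where $\chi$ is respectively
$$-\tfrac12+\tfrac{1-1/d}{t},\qquad-\tfrac12+(1-\tfrac1d)(1-\tfrac1t),\qquad\tfrac12-\tfrac1t.$$
These exponents are negative in the stated cases. Sum over $n$. ∎

For $w\in S^1(\mathcal T)$ put $\operatorname{jmp}(w;K)=h_K^{1/2}\|[A\nabla w\cdot n]\|_{\partial K\cap\Omega}$. The field $A\nabla\psi_\mu$ is locally constant off $\Sigma_\mu$ and is bounded by $Ch_\mu^{-d/2}$. Consequently,
$$\operatorname{jmp}(\psi_\mu;N(K))\lesssim Z(K,\mu)\qquad(K\in\mathcal T,\ \mu\in\mathcal H(\mathcal T)),\tag{4.1}$$
$$|a(\psi_\mu,\psi_\lambda)|\lesssim Z(K_\lambda,\mu)\qquad(h_\lambda\le h_\mu).\tag{4.2}$$
For (4.2), note that the integral vanishes if $\operatorname{supp}\psi_\lambda$ misses $\Sigma_\mu$. Moreover, if a vector field $G$ is supported on $N(K)$, then
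$$|(G,\nabla\psi_\mu)|\lesssim W(K,\mu)\|G\|\qquad(K\in\mathcal T,\ \mu\in\mathcal H(\mathcal T)).\tag{4.3}$$
In (4.1) and (4.3), a nonzero left side forces $h_K\lesssim h_\mu$, because $\mathcal T$ refines the star of $\mu$.

By (4.2) and Lemma 4, the Gram matrix $\Gamma=(a(\psi_\mu,\psi_\lambda))$ is bounded on $\ell^2$ and $\ell^s$. Thus $\|\nabla\sum a_\mu\psi_\mu\|\lesssim\|a\|_2$. By duality, the map
$$H:L^2(\Omega)^d\to\ell^2(\mathcal H),\qquad HG=\big((G,\nabla\psi_\mu)\big)_\mu,$$
is bounded.

Conversely, every $w\in S^1(\mathcal T)$ has a representation
$$w=\sum_{\mu\in\mathcal H(\mathcal T)}a_\mu\psi_\mu,\qquad\|a\|_2\lesssim\|\nabla w\|.\tag{4.4}$$
This is the stable multilevel decomposition of Chen, Nochetto and Xu [CNX], valid in any dimension under (M1). They pass from $\mathcal T_0$ to $\mathcal T$ through conforming meshes, bisecting one edge at a time. Their decomposition uses the hat functions of $\mathcal T_0$ and $\mathcal T$ and, at each step, the hats at the midpoint and endpoints of the bisected edge. All of these belong to $\mathcal H(\mathcal T)$, and each index occurs boundedly often.

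### The matrix equation

Let $\Lambda=\mathcal H\sqcup(\mathbb F\times\{1,\dots,m\})$. Define $\Psi_{\mathcal T}:\ell^2(\Lambda)\to X_{\mathcal T}$ by
$$\Psi_{\mathcal T}(a,c)=\iota\sum_{\mu\in\mathcal H(\mathcal T)}a_\mu\psi_\mu+\sum_{K\in\mathcal T}\sum_ic_{K,i}\varphi_{K,i}.$$
By (H2), the bound on $\Gamma$, and (4.4), its restriction to $\mathcal K_{\mathcal T}=(\ker\Psi_{\mathcal T})^\perp$ is an isomorphism onto $X_{\mathcal T}$, with uniform bounds in both directions.

Define $B_{\mathcal T}$, $r_{\mathcal T}$ and $\xi_{\mathcal T}\in\mathcal K_{\mathcal T}$ by
$$(B_{\mathcal T}y,y')=b_{\mathcal T}(\Psi_{\mathcal T}y,\Psi_{\mathcal T}y'),$$
$$(r_{\mathcal T},y')=f_{\mathcal T}(\Psi_{\mathcal T}y')-b_{\mathcal T}(\iota I_{\mathcal T}u,\Psi_{\mathcal T}y'),\qquad\Psi_{\mathcal T}\xi_{\mathcal T}=x_{\mathcal T}-\iota I_{\mathcal T}u.$$
Then $B_{\mathcal T}\xi_{\mathcal T}=r_{\mathcal T}$.

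Let $D_{\mathcal T}$ be the coordinate projection onto $\mathcal H(\mathcal T)$, and put $Y_{\mathcal T}c=\sum_{K\in\mathcal T}\sum_ic_{K,i}\beta_{K,i}$. By (H3) and (H4),
$$B_{\mathcal T}=\begin{pmatrix}D_{\mathcal T}\Gamma D_{\mathcal T}&D_{\mathcal T}HY_{\mathcal T}\\ B'_{\mathcal T}&B''_{\mathcal T}\end{pmatrix},\tag{4.5}$$
where
$$|B'_{\mathcal T}((K,i),\mu)|\lesssim Z(K,\mu),\qquad|B''_{\mathcal T}((K,i),(K',i'))|\lesssim\mathbf 1_{K'\in\mathcal N(K)}.\tag{4.6}$$
For the first bound, take $v=t\psi_\mu$ in (H4), divide by $t$, let $t\to\infty$, and use (4.1). The second follows from (H1)–(H3).

By (4.3), the upper right block of (4.5) is dominated entrywise by $CW^\top$. Lemma 4 therefore gives the first of the bounds
$$\|B_{\mathcal T}\|_{\ell^s\to\ell^s}\lesssim1,\qquad\|B_{\mathcal T}\|_{\ell^2\to\ell^2}\lesssim1.\tag{4.7}$$
The second follows from (H1).

The hat part of $r_{\mathcal T}$ is $D_{\mathcal T}HG_{\mathcal T}$, where $G_{\mathcal T}=A\nabla(u-I_{\mathcal T}u)+G^0_{\mathcal T}$. Here $G^0_{\mathcal T}=0$ if $f_{\mathcal T}(\iota w)=(f,w)$. In the other case of (H4),
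$$G^0_{\mathcal T}|_K=-|K|^{-1}\int_Kf(x)(x-x_K)\,dx,$$
with $x_K$ the barycentre. Then $\|G^0_{\mathcal T}\|_K\lesssim h_K\|f-\Pi_0f\|_K\le e(K)$, because $p\le2$. Hence (3.3), (3.6) and (H4) give
$$\|G_{\mathcal T}\|_K+|r_{\mathcal T}(K,i)|\lesssim e(N^+(K))\qquad(K\in\mathcal T).\tag{4.8}$$
Both $G_{\mathcal T}|_K$ and $r_{\mathcal T}(K,i)$ depend on $\mathcal T$ only through $N^+(K)$.

**Lemma 5.**

(a) *We have $\|\xi_{\mathcal T}\|_2\lesssim E(\mathcal T)$. For each $\varepsilon>0$ there is a polynomial $\pi_\varepsilon$, independent of $\mathcal T$ and $f$, such that*
$$\|\xi_{\mathcal T}-\pi_\varepsilon(B_{\mathcal T})r_{\mathcal T}\|_2\le\varepsilon E(\mathcal T).$$

(b) *There is a fixed nonnegative matrix $M$, indexed by $\mathbb F\times\Lambda$ and bounded on $\ell^2$ and $\ell^s$, such that*
$$\eta_{\mathcal T}(K)\lesssim e(N^+(K))+(M|\xi_{\mathcal T}|)(K)\qquad(K\in\mathcal T),\tag{4.9}$$
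*where the absolute value is taken entrywise. In particular, $\eta_{\mathcal T}\simeq E(\mathcal T)$.*

*Proof.* (a) The operator $B_{\mathcal T}$ maps $\mathcal K_{\mathcal T}$ into itself and inherits (H1) there. So $\|\xi_{\mathcal T}\|_2\lesssim\|r_{\mathcal T}\|_2\lesssim E(\mathcal T)$ by (4.8).

For a small fixed $\omega>0$, the operator $I-\omega B_{\mathcal T}$ in the coercive case, or $I-\omega B_{\mathcal T}^2$ in the symmetric case, is a uniform strict contraction on $\mathcal K_{\mathcal T}$. Define $\pi_\varepsilon$ by $1-t\pi_\varepsilon(t)=(1-\omega t)^n$, respectively $(1-\omega t^2)^n$, with $n$ large.

(b) Write $\xi_{\mathcal T}=(a,c)$ and $w=\sum_{\mu\in\mathcal H(\mathcal T)}a_\mu\psi_\mu$. Then $x_{\mathcal T}=\iota(I_{\mathcal T}u+w)+\sum c_{K,i}\varphi_{K,i}$. Since $w$ is continuous and piecewise affine, adding it changes only the flux jump term of $\rho_{\mathcal T}$. By (H5), (3.6) and (4.1), estimate (4.9) holds with
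$$(M|\xi|)(K)=\sum_\mu Z(K,\mu)|a_\mu|+\sum_{K'\in\mathcal N(K)}\sum_i|c_{K',i}|.$$
This matrix is bounded by Lemma 4. Summing (4.9) gives $\eta_{\mathcal T}\lesssim E(\mathcal T)$, and the converse is in (H5). ∎

## 5. Linear convergence

A *chain* is any sequence $\mathcal T^1\le\mathcal T^2\le\cdots$ in $\mathbb T$. Along a chain we write $y_j$ for $y_{\mathcal T^j}$.

Call a family $(y_{\mathcal T})$ in a fixed Hilbert space *tame* if it has two properties:

- $\|y_{\mathcal T}\|\lesssim E(\mathcal T)$;
- for each $\varepsilon>0$, along every chain, the set $\{y_j\}$ can be covered by $N(\varepsilon)$ balls of radius $\varepsilon E(\mathcal T^1)$, where $N(\varepsilon)$ is independent of the chain and of $f$.

After doubling the radii, the centres can be taken in the set itself. Linear combinations of tame families are tame.

Call a uniformly bounded family of operators $(O_{\mathcal T})$ *regular* if, along every chain and for every fixed vector $y$,
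$$\sum_j\|(O_{j+1}-O_j)y\|^2\lesssim\|y\|^2.$$

**Lemma 6.**

(a) *If $\|y_{\mathcal T}\|\lesssim E(\mathcal T)$ and $\sum_j\|y_{j+1}-y_j\|^2\lesssim E(\mathcal T^1)^2$ along every chain, then $(y_{\mathcal T})$ is tame.*

(b) *If $(O_{\mathcal T})$ is regular and $(y_{\mathcal T})$ is tame, then $(O_{\mathcal T}y_{\mathcal T})$ is tame.*

*Proof.* Put $E_*=E(\mathcal T^1)$. We may assume $E_*>0$.

(a) Suppose $n$ of the $y_j$ have mutual distances greater than $\varepsilon E_*$. Their meshes form a chain, and $E$ is monotone, so $(n-1)\varepsilon^2\lesssim1$. A maximal separated set gives the cover.

(b) Cover $\{y_j\}$ by boundedly many balls of radius $\varepsilon E_*$ whose centres $z$ satisfy $\|z\|\lesssim E_*$. For each centre, the argument of (a) covers $\{O_jz\}_j$ by $1+C\varepsilon^{-2}$ balls of radius $\varepsilon E_*$. Enlarged by a fixed factor, all these balls together cover $\{O_jy_j\}$. ∎

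**Proposition 7.** *The family $(\xi_{\mathcal T})$ is tame.*

*Proof.* Fix a chain. A simplex $K$ belongs to the mesh during an interval of steps. In that interval, $N^+(K)$ changes only when one of its members is bisected. These members lie in $\mathcal N(K)$, and each is bisected at most once. We conclude:

$(*)$ A quantity that is zero for $K\notin\mathcal T$, and otherwise depends only on $K$ and $N^+(K)$, changes a bounded number of times along the chain.

*The operators.* We show that every factor in (4.5) is regular. The operators $\Gamma$ and $H$ are constant. The $D_j$ are increasing orthogonal projections, so they are regular.

The $Y_j$ are uniformly bounded, by finite overlap of the patches. Let $c^j$ be the restriction of $c$ to those indices whose field $\beta_{K,i}$ changes at step $j$. Then
$$\|(Y_{j+1}-Y_j)c\|=\|(Y_{j+1}-Y_j)c^j\|\lesssim\|c^j\|_2,$$
and $\sum_j\|c^j\|_2^2\lesssim\|c\|_2^2$ by $(*)$.

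Let $O$ be $B'$ or $B''$. By (4.6), $O_j$ is dominated entrywise by a fixed $\ell^2$-bounded matrix $\bar O$. Each entry changes boundedly often, by $(*)$ and the monotonicity of $\mathcal H(\mathcal T)$. Hence, entrywise,
$$\sum_j|(O_{j+1}-O_j)y|\lesssim\bar O|y|.$$
Squaring and summing over the entries proves regularity. By Lemma 6(b), $B_{\mathcal T}$ maps tame families to tame families.

*The right-hand side.* Put $\bar e(K)=e(\mathcal N(K)\cap\mathbb F(\mathcal T^1))$. For every mesh of the chain and every element $K$ of it, $e(N^+(K))\le\bar e(K)$. By Lemma 3,
$$\sum_{K\in\mathbb F}\bar e(K)^2\lesssim E(\mathcal T^1)^2.\tag{5.1}$$
Apply $(*)$ and (4.8) to the pieces $G_{\mathcal T}\mathbf 1_K$, $K\in\mathcal T$, and to the entries $r_{\mathcal T}(K,i)$. This gives
$$\sum_j\Big(\|G_{j+1}-G_j\|^2+\sum_{K,i}|r_{j+1}(K,i)-r_j(K,i)|^2\Big)\lesssim\sum_K\bar e(K)^2\lesssim E(\mathcal T^1)^2.$$
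By Lemma 6, $(r_{\mathcal T})$ is tame.

Hence $(\pi(B_{\mathcal T})r_{\mathcal T})$ is tame for each fixed polynomial $\pi$. Lemma 5(a) transfers the covers to $(\xi_{\mathcal T})$. ∎

**Proposition 8.** *For every $\kappa\in(0,1)$ there is an integer $L$, independent of $f$, such that the adaptive meshes satisfy $E(\mathcal T_{i+L})\le\kappa E(\mathcal T_i)$ for all $i$.*

*Proof.* Consider the chain $(\mathcal T_j)_{j\ge i}$, with $\bar e$ as above, and assume $E_*=E(\mathcal T_i)>0$. Call $j\ge i$ *slow* if $E(\mathcal T_j)>\kappa E_*$.

Cover $\{\xi_j\}$ by $N(\varepsilon)$ balls of radius $\varepsilon E_*$ with centres of norm $\lesssim E_*$. Fix one ball, with centre $y$, and put $z=\bar e+M|y|\in\ell^2(\mathbb F)$. By (5.1), $\|z\|_2\lesssim E_*$.

If $j$ is slow and $\xi_j$ lies in this ball, then (H5), the marking criterion and (4.9) give
$$\sqrt\theta\,\kappa E_*\lesssim\eta_j(\mathcal M_j)\lesssim\|z\|_{\ell^2(\mathcal M_j)}+\varepsilon E_*.$$
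Choose $\varepsilon$ to be a small multiple of $\sqrt\theta\kappa$. Then $\|z\|^2_{\ell^2(\mathcal M_j)}\gtrsim\theta\kappa^2E_*^2$.

The sets $\mathcal M_j\subset\mathbb F$ are pairwise disjoint, because marked elements are bisected. Each ball therefore accounts for at most $C/(\theta\kappa^2)$ slow indices. So there are at most $L=\lceil CN(\varepsilon)/(\theta\kappa^2)\rceil$ slow indices in total. By monotonicity of $E$, the index $i+L$ is not slow. ∎

Taking $\kappa=1/2$ and using $\eta_{\mathcal T}\simeq E(\mathcal T)$ proves (2.2).

## 6. Concentration of the estimator

The next result is a version, for all admissible methods, of the estimator concentration of [DS].

**Proposition 9.** *For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For every $\mathcal T\in\mathbb T$ and every $\mathcal R\subset\mathcal T$, there is $\mathcal S\subset\mathcal T$ with*
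$$\#\mathcal S\le C_\varepsilon\#\mathcal R,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal S)\le C_\varepsilon\,e(\mathcal T\setminus\mathcal R)+\varepsilon E(\mathcal T).$$

*Proof.* If $\mathcal R=\emptyset$, take $\mathcal S=\emptyset$ and use Lemma 5(b). Otherwise put
$$\mathcal R^+=\{K\in\mathcal T:N^+(K)\cap\mathcal R\ne\emptyset\}.$$
Then $\#\mathcal R^+\lesssim\#\mathcal R$.

Split $r_{\mathcal T}=r'+r''$, where $r'$ is formed from the pieces $G_{\mathcal T}\mathbf 1_K$ and the entries $r_{\mathcal T}(K,i)$ with $K\in\mathcal R^+$. By (4.8) and the boundedness of $H$,
$$\|r''\|_2\lesssim e(\mathcal T\setminus\mathcal R).$$
By (4.3), Lemma 4, (4.8) and Hölder's inequality,
$$\|r'\|_s\lesssim\Big(\sum_{K\in\mathcal R^+}e(N^+(K))^s\Big)^{1/s}\lesssim(\#\mathcal R)^{1/s-1/2}E(\mathcal T).$$

Put $z=M|\pi_\varepsilon(B_{\mathcal T})r'|$. By (4.7), there is a constant $C'_\varepsilon$ such that
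$$\|z\|_s\le C'_\varepsilon(\#\mathcal R)^{1/s-1/2}E(\mathcal T),\qquad\|\pi_\varepsilon(B_{\mathcal T})r''\|_2\le C'_\varepsilon\,e(\mathcal T\setminus\mathcal R).$$

Deleting the $n$ largest entries of $z$ leaves a vector of $\ell^2$ norm at most $n^{1/2-1/s}\|z\|_s$, since each remaining entry is at most $n^{-1/s}\|z\|_s$. Because $s<2$, this norm is at most $\varepsilon E(\mathcal T)$ for some $n\le C''_\varepsilon\#\mathcal R$.

Let $\mathcal S$ consist of $\mathcal R^+$ and those elements of $\mathcal T$ that index these $n$ entries. By (4.9) and Lemma 5(a),
$$\eta_{\mathcal T}(\mathcal T\setminus\mathcal S)\lesssim(1+C'_\varepsilon)\,e(\mathcal T\setminus\mathcal R)+\varepsilon E(\mathcal T),$$
with a hidden constant independent of $\varepsilon$. Rescale $\varepsilon$. ∎

## 7. Instance optimality

Let $c_1>0$ satisfy $\eta_{\mathcal T}\ge c_1E(\mathcal T)$. Fix, in this order:

- $\varepsilon=\frac12c_1\sqrt{1-\theta}$;
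- $\kappa\in(0,1)$ with $\sqrt2\,C_\varepsilon\kappa\le\varepsilon$;
- $L$ from Proposition 8.

**Claim.** *If $\mathcal T_*\in\mathbb T$ satisfies $E(\mathcal T_*)\le\kappa E(\mathcal T_n)$, then*
$$\#\mathcal T_n-\#\mathcal T_0\le C_1(\#\mathcal T_*-\#\mathcal T_0).$$

*Proof.* Let $\mathcal B_*\subset\mathbb F$ be the set of simplices bisected in passing from $\mathcal T_0$ to $\mathcal T_*$. Then $\#\mathcal B_*=\#\mathcal T_*-\#\mathcal T_0$. For $j\le n$ define
$$\mathcal R_j=(\mathcal T_j\setminus\mathcal T_{j+L})\cap\mathcal B_*.$$
These are the current elements that are bisected both in $\mathcal T_*$ and within the next $L$ adaptive steps.

An element of $\mathcal T_j\setminus\mathcal R_j$ either belongs to $\mathcal T_{j+L}$ or is contained in an element of $\mathcal T_*$. By (3.1), Proposition 8 and $E(\mathcal T_n)\le E(\mathcal T_j)$,
$$e(\mathcal T_j\setminus\mathcal R_j)^2\le E(\mathcal T_{j+L})^2+E(\mathcal T_*)^2\le2\kappa^2E(\mathcal T_j)^2.$$
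Proposition 9 gives $\mathcal S_j\subset\mathcal T_j$ with $\#\mathcal S_j\le C_\varepsilon\#\mathcal R_j$ and
$$\eta_j(\mathcal T_j\setminus\mathcal S_j)\le2\varepsilon E(\mathcal T_j)\le\sqrt{1-\theta}\,\eta_j.$$
So $\mathcal S_j$ satisfies the marking criterion, and $\#\mathcal M_j\le C_{\rm mark}C_\varepsilon\#\mathcal R_j$.

A given simplex belongs to $\mathcal T_j\setminus\mathcal T_{j+L}$ for at most $L$ values of $j$. Therefore $\sum_j\#\mathcal R_j\le L\,\#\mathcal B_*$. By (M2),
$$\#\mathcal T_n-\#\mathcal T_0\lesssim\sum_{j<n}\#\mathcal M_j\le C_{\rm mark}C_\varepsilon L\,(\#\mathcal T_*-\#\mathcal T_0).\qquad∎$$

Now take $c=1/(2C_1)$ and let $\mathcal T_*$ attain the minimum in (2.3). If $\mathcal T_n=\mathcal T_0$, then $\mathcal T_*=\mathcal T_0$, and (2.3) follows from Lemma 5(b). Otherwise the conclusion of the claim fails, so $E(\mathcal T_*)>\kappa E(\mathcal T_n)\gtrsim\eta_n$. This proves (2.3) and completes the proof of Theorem 1. ∎

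## 8. Proof of Theorem 2

In each case $n_0$ is a sufficiently large fixed integer. A basis function shared by several elements is attached as a generator to each of them.

### 8.1 DG, Lagrange and Crouzeix–Raviart methods

Let $\gamma$ be the maximum of $1$ and the penalty parameter. Take $X_{\mathcal T}=\mathcal P_p(\mathcal T)$ with
$$\|v\|_X^2=\|\nabla_hv\|^2+\gamma\sum_Fh_F^{-1}\|[v]\|_F^2.$$
In primal form [ABCM], all the listed DG methods have $f_{\mathcal T}(y)=(f,y)$ and
$$b_{\mathcal T}(v,y)=(A\nabla_hv,\nabla_hy)-\sum_F\langle\{A\nabla v\cdot n\},[y]\rangle_F-\chi\sum_F\langle\{A\nabla y\cdot n\},[v]\rangle_F+\sum_Kj_K([v],[y]).$$
Here $\chi\in\{1,0,-1\}$, and $\{\cdot\}$ is an average with bounded weights summing to one. The bilinear forms $j_K$ satisfy
$$|j_K([v],[y])|\lesssim\gamma h_K^{-1}\|[v]\|_{\partial K}\|[y]\|_{\partial K}.$$
The weights and the $j_K$ are taken to be determined by the adjacent elements. The estimator is the standard one, $\eta_{\mathcal T}(K)=\rho_{\mathcal T}(x_{\mathcal T};K)$.

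Let $\iota$ be the inclusion. As generators take the continuous Lagrange basis functions multiplied by $h_K^{1-d/2}$, and the elementwise Lagrange basis functions multiplied by $\gamma^{-1/2}h_K^{1-d/2}$. They have norm $\lesssim1$ and finite overlap.

**(H1)** is the hypothesis.

**(H2).** Let $w\in S^1(\mathcal T)$ be the Scott–Zhang interpolant of $Jv$. By (3.2),
$$\|\nabla w\|+\|h^{-1}(Jv-w)\|+\gamma^{1/2}\|h^{-1}(v-Jv)\|\lesssim\|v\|_X.\tag{8.1}$$
Expand $Jv-w$ in the first set of generators and $v-Jv$ in the second. The reverse inequality in (H2) follows from finite overlap.

**(H3).** If one argument of $b_{\mathcal T}$ is conforming, the $j_K$ vanish and only the gradient of that argument appears. Inverse trace inequalities and Riesz representation among piecewise polynomial fields on the patch give $\alpha_{K,i}$ and $\beta_{K,i}$. The remaining assertions hold because the form is local.

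**(H4).** The two identities are immediate. For $v\in S^p(\mathcal T)$, integration by parts gives
$$(f,y)-b_{\mathcal T}(v,y)=\sum_K(f+\operatorname{div}A\nabla v,y)_K-\sum_{F\not\subset\partial\Omega}\langle[A\nabla v\cdot n],\{y\}'\rangle_F,$$
where $\{\cdot\}'$ is the average with the weights exchanged. This yields the residual bound.

**(H5).** The local bound follows from the triangle inequality and inverse estimates. For $w\in S^1(\mathcal T)$,
$$(f,w)-(A\nabla_hx_{\mathcal T},\nabla w)=-\chi\sum_F\langle\{A\nabla w\cdot n\},[x_{\mathcal T}]\rangle_F\lesssim\eta_{\mathcal T}\|\nabla w\|.$$
Now (3.5) gives $E(\mathcal T)+\|\nabla_h(u-x_{\mathcal T})\|\lesssim\eta_{\mathcal T}$.

None of the constants in (H2)–(H5) depends on $\gamma$. Theorem 1 is therefore uniform on any range of penalties on which (H1) is uniform, including ranges $[\gamma_0,\infty)$ for interior penalty methods.

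For Lagrange elements, restrict to $S^p(\mathcal T)$ and keep only the first set of generators.

For the Crouzeix–Raviart element take $p=\gamma=1$ and $j_K=0$. Jumps have mean zero. Hence the face terms of $b_{\mathcal T}$ vanish and $\|v\|_X\simeq\|\nabla_hv\|$, which gives (H1). Use the scaled Crouzeix–Raviart basis as generators and expand $v-w$ in it. The rest of the verification is unchanged.

### 8.2 Mixed, HDG, WG and mixed DG methods

The unknown is $y=(y_0,\hat y)$. Here $y_0\in\mathcal P_k(\mathcal T)$, and $\hat y$ has degree $l$ on each face and vanishes on $\partial\Omega$. Put $\delta y=\Pi_ly_0-\hat y$ on each $\partial K$. Define the flux $\sigma(y)|_K\in Q(K)$ by
$$(A^{-1}\sigma(y),q)_K=-(y_0,\operatorname{div}q)_K+\langle\hat y,q\cdot n\rangle_{\partial K}=(\nabla y_0,q)_K-\langle\delta y,q\cdot n\rangle_{\partial K}\tag{8.2}$$
for all $q\in Q(K)$. The method is
$$b_{\mathcal T}(x,y)=(A^{-1}\sigma(x),\sigma(y))+j(x,y),\qquad f_{\mathcal T}(y)=(f,y_0),$$
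with one of the following choices, in which $\gamma>0$ is arbitrary.

| Case | $Q(K)$ and $k$ | $l$ | $j(x,y)$ | $\zeta$ |
|---|---|---|---|---|
| (a) | $\mathcal P_{p-1}^d$, $k=p$ | $p-1$ or $p$ | $\sum_K\gamma h_K^{-1}\langle\delta x,\delta y\rangle_{\partial K}$ | $0$ |
| (b) | $RT_{p-1}$, $k=p-1$; or $\mathcal P_{p-1}^d$, $k=p-2\ge0$ | $p-1$ | $0$ | $0$ |
| (c) | as in (b), $k\ge1$ | $p-1$ | $\sum_K\gamma h_K\langle\delta x,\delta y\rangle_{\partial K}$ | $\nu=2$ |
| (d) | as in (b), $k\ge1$ | $p-1$ | $\sum_{F\not\subset\partial\Omega}\gamma h_F\langle\{\delta x\},\{\delta y\}\rangle_F$ | $\nu=2$ |
| (e) | $\mathcal P_{p-1}^d$, $k=p-1\ge1$ | $p-1$ | $\sum_K\gamma\langle\delta x,\delta y\rangle_{\partial K}$ | $\nu=1$ |

Here $\{\cdot\}$ is the arithmetic mean. In all cases $\mathcal P_{p-1}^d\subset Q(K)$, $\operatorname{div}Q(K)\subset\mathcal P_k$ and $Q(K)\cdot n\subset\mathcal P_l$ on each face.

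**Identification of the methods.** Put $\boldsymbol p_h=-\sigma(x_{\mathcal T})$.

- Case (b) is the hybridized Raviart–Thomas or Brezzi–Douglas–Marini method.
- Cases (a), (c) and (e) are HDG with $\tau=\gamma h_K^{-1}$, $\gamma h_K$ and $\gamma$, respectively.
- In (a) and (c), setting $\hat{\boldsymbol p}_h\cdot n=\boldsymbol p_h\cdot n+\tau\,\delta x_{\mathcal T}$ turns the equations into the WG method of [HWWX] with parameter $1/\tau$; compare [C].
- In (d), the face equations read $\hat x=\{x_0\}+(\gamma h_F)^{-1}[\boldsymbol p_h\cdot n]$. Substituting this gives the mixed DG method of [HWWX].

**The estimator.** Define $u_{\mathcal T}\in\mathcal P_p(\mathcal T)$ by the usual local postprocessing. It has the same element means as $x_0$, and
$$(A\nabla u_{\mathcal T}-\sigma(x_{\mathcal T}),\nabla q)_K=0\qquad\text{for all }q\in\mathcal P_p.$$
Set
$$\eta_{\mathcal T}(K)^2=\rho_{\mathcal T}(u_{\mathcal T};K)^2+\|\sigma(x_{\mathcal T})-A\nabla u_{\mathcal T}\|_K^2.$$

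**Cases (a)–(d).** Use the norm
$$\|y\|_X^2=\sum_K|y|_K^2,\qquad|y|_K^2=\|\nabla y_0\|_K^2+h_K^{-1}\|y_0-\hat y\|_{\partial K}^2.$$
Put $\iota v=(\Pi_kv,\Pi_lv)$. As generators take $L^2$-orthonormal bases of the cell and face polynomials, multiplied by $h_K$ and $h_K^{1/2}$ respectively.

**(H1).** Boundedness follows from inverse estimates. In (a), take $q=\nabla y_0$ in (8.2) and use $\|y_0-\Pi_ly_0\|_{\partial K}\lesssim h_K^{1/2}\|\nabla y_0\|_K$. This gives
$$|y|_K\lesssim\|\sigma(y)\|_K+h_K^{-1/2}\|\delta y\|_{\partial K},$$
and hence coercivity for every $\gamma>0$.

In (b)–(d), the Raviart–Thomas or Brezzi–Douglas–Marini degrees of freedom provide $q\in Q(K)$ with $q\cdot n=-h_K^{-1}\delta y$, $(q,\nabla y_0)_K=\|\nabla y_0\|_K^2$ and $\|q\|_K\lesssim|y|_K$. Then (8.2) gives coercivity in the form
$$|y|_K\lesssim\|\sigma(y)\|_K.\tag{8.3}$$

**(H2).** The scaled jumps of $y_0$ are bounded by $\|y\|_X$. Estimate (8.1), with penalty weight $1$, gives $w\in S^1(\mathcal T)$ with $\|\nabla w\|+\|h^{-1}(y_0-w)\|\lesssim\|y\|_X$. Therefore
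$$y-\iota w=\big(\Pi_k(y_0-w),\ \Pi_l(\hat y-y_0)+\Pi_l(y_0-w)\big)$$
has generator coefficients of $\ell^2$ norm $\lesssim\|y\|_X$. The reverse inequality follows from $\|\iota w\|_X\lesssim\|\nabla w\|$ and finite overlap.

**(H3) and (H4).** For $v\in S^p(\mathcal T)$, equation (8.2) and polynomial approximation give
$$\sigma(\iota v)=A\nabla v,\qquad h_K^{-1/2}\|\delta\iota v\|_{\partial K}\lesssim\min_{q\in\mathcal P_k}\|\nabla(v-q)\|_K.\tag{8.4}$$
On each element, $\sigma(\iota v)$ and $\delta\iota v$ depend only on $\nabla v$. Since the form is local, (H3) follows.

By (8.4), $j(\iota v,\cdot)=0$ in (a) and (b), and $j(\iota w,\cdot)=0$ for $w\in S^1(\mathcal T)$ in all cases. Thus $b_{\mathcal T}(\iota v,\iota w)=a(v,w)$. Also $f_{\mathcal T}(\iota w)=(f,\Pi_kw)$, and $k=0$ occurs only when $p\le2$.

Taking $q=A\nabla v$ in (8.2) gives
$$f_{\mathcal T}(y)-b_{\mathcal T}(\iota v,y)=\sum_K(f+\operatorname{div}A\nabla v,y_0)_K-\sum_{F\not\subset\partial\Omega}\langle[A\nabla v\cdot n],\hat y\rangle_F-j(\iota v,y).\tag{8.5}$$
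By (8.4) and the table, $|j(\iota v,y)|\lesssim\sum_K\zeta_K(v)|y|_{N^1_{\mathcal T}(K)}$. This proves (H4).

**(H5).** The postprocessing is linear and elementwise. It maps $\iota v$ to $v$, and it maps each generator to a locally supported $z$ with $\|h^{-1}z\|\lesssim1$. Together with (8.4), this gives the local bound.

For $w\in S^1(\mathcal T)$,
$$(A\nabla_hu_{\mathcal T},\nabla w)=(\sigma(x_{\mathcal T}),\nabla w)=b_{\mathcal T}(x_{\mathcal T},\iota w)=(f,\Pi_kw).$$
So the supremum in (3.5) vanishes if $k\ge1$. If $k=0$, it is at most $C\|h(f-\Pi_0f)\|\lesssim\rho_{\mathcal T}(u_{\mathcal T})$, because $p\le2$. Hence
$$E(\mathcal T)+\|\nabla_h(u-u_{\mathcal T})\|+\|A\nabla u-\sigma(x_{\mathcal T})\|\lesssim\eta_{\mathcal T}.$$

**Case (e).** We first eliminate the highest-degree cell modes. Let $X^\perp$ consist of the pairs $(y_0,0)$ with $y_0$ orthogonal to $\mathcal P_{k-1}$ on each element. The flux $\sigma$ vanishes on $X^\perp$.

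If such a $y_0$ vanishes on a face of $K$, then $y_0=\lambda q$ with $\lambda$ a barycentric coordinate and $q\in\mathcal P_{k-1}$. Orthogonality gives $\int_K\lambda q^2=0$, so $y_0=0$ on $K$. By scaling, $\|y_0\|_K\lesssim h_K^{1/2}\|y_0\|_{\partial K}$ on $X^\perp$.

Let $X_{\mathcal T}$ be the $b_{\mathcal T}$-orthogonal complement of $X^\perp$, and let $P$ be the projection onto it along $X^\perp$. Then $y-Py=(y^\perp,0)$, where $y^\perp|_{\partial K}$ is an $L^2(\partial K)$-orthogonal projection of $\delta y$. So $P$ acts elementwise, and
$$h_K^{-1}\|y^\perp\|_K\lesssim h_K^{-1/2}\|\delta y\|_{\partial K},\qquad|Py|_K\lesssim|y|_K.$$
The Galerkin solution in $X_{\mathcal T}$ is the image under $P$ of the HDG solution. It has the same flux and the same cell means, and hence the same $u_{\mathcal T}$ and the same indicators. It therefore suffices to treat the method on $X_{\mathcal T}$.

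For $y\in X_{\mathcal T}$ put $y'=(\Pi_{k-1}y_0,\hat y)$. Then $y=Py'$. Estimate (8.3) for the Brezzi–Douglas–Marini pair gives
$$|y|_K\lesssim|y'|_K\lesssim\|\sigma(y')\|_K=\|\sigma(y)\|_K,$$
which proves (H1).

Use the map $P\iota$ and the generators $P\varphi_{K,i}$. For $w\in S^1(\mathcal T)$ we have $P\iota w=\iota w$, because $\delta\iota w=0$. For $y\in X_{\mathcal T}$ we have $b_{\mathcal T}(P\iota v,y)=b_{\mathcal T}(\iota v,y)$. Applying $P$ to the splitting above gives (H2). The proofs of (H3)–(H5) from (8.4) and (8.5) are unchanged. This completes the proof of Theorem 2. ∎

**Scope.** The discrete problems are assumed to be solved exactly, and the constants are not claimed to be uniform in $p$ or as $\theta$ tends to $0$ or $1$. In cases (c)–(e), optimality refers to the total error including $\zeta$, and the variants with piecewise constant cell unknowns are not covered.
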